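\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,geometry,hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{corollary}[prop]{Corollary}
\newtheorem{definition}[prop]{Definition}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Z}{\mathfrak{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\bA}{\mathbf{A}}
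\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bZ}{\mathbf{Z}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Ind}{Ind}

\title[Spherical varieties in families]{Spherical varieties in families and finiteness of multiplicities for $p$-adic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\bG$ be a connected reductive group over a $p$-adic field $F$ and let $\bX$ be a $\bG$-variety. We prove that $C_c^\infty(\bX(F),\ZZ[1/p])$ is finitely generated in each depth if and only if a minimal parabolic subgroup has finitely many orbits on $\bX(F)$. This applies to every spherical variety, and Whittaker twists are allowed. It follows that multiplicities on spherical varieties are finite, over $\C$ and in every characteristic $\ell\neq p$. Over $\C$ this proves the finite multiplicity conjecture for $p$-adic fields, which was known for symmetric varieties and for wavefront varieties of split groups. We deduce that the space of test functions is admissible over the integral Bernstein center, and that the characters of the center occurring in it are compatible with reduction modulo $\ell$. For the space of matrices, these properties come from the type II theta correspondence in families of Moss and Trias. The main step is to show that cuspidal functions on a spherical variety have compact support modulo the center, which we do using instability in the sense of geometric invariant theory.
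\end{abstract}

\maketitle

\section{Introduction}

The Weil representation of a type II dual pair is the space of test functions on $n\times m$ matrices. These matrices form a spherical variety for $\GL_n\times\GL_m$, that is, a Borel subgroup has a dense orbit on them. The relative Langlands program \cite{SV} treats the type II theta correspondence as one case of the spectral decomposition of a spherical variety. Other cases include Whittaker and Shalika models, the branching laws of Gan, Gross and Prasad, and the local theory of many periods of automorphic forms. To study congruences in any of these settings one needs a theory with coefficients in a $\ZZ[1/p]$-algebra, or a theory ``in families''.

Moss and Trias \cite{MT} built such a theory for matrices. Multiplicity one is lost in non-banal characteristic (see also \cite{Dro}), so they formulate the correspondence in terms of the Bernstein center. Its application to irreducible representations rests on a finiteness property \cite[Lem 8.3]{MT}: the Weil representation is finitely generated in each depth and admissible over the center. Their proof uses the fact that each rank stratum is parabolically induced from a regular representation.

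A general spherical variety has no such description. Even with complex coefficients, it has been an open problem whether irreducible representations occur on it with finite multiplicity. Over the real numbers this is a theorem of Kobayashi and Oshima \cite{KO}. Over $p$-adic fields it was proved by Delorme \cite{Del} for symmetric varieties, and by Sakellaridis and Venkatesh \cite[Th 5.1.5]{SV} for split groups and varieties satisfying their \emph{wavefront} condition. That condition fails, for instance, for $\mathrm{SO}_{2n+1}/\GL_n$. The general statement was conjectured by Aizenbud, Avni and Gourevitch \cite{AAG}. In this paper we prove it, together with its refinement in families.

Let $F$ be a finite extension of $\QQ_p$, with ring of integers $\OO$, uniformizer $\varpi$ and residue field of order $q$. Varieties over $F$ are written in bold, their sets of $F$-points in italics, and Lie algebras in Gothic letters. Let $\bG$ be a connected reductive group with center $\bZ$, let $\bP=\bM\bN$ be a minimal parabolic $F$-subgroup, and let $\bA$ be the maximal split torus of $\bM$. For a commutative $\ZZ[1/p]$-algebra $R$, a smooth $R[G]$-module $V$ is the direct sum of its summands $V_r$ of depth $r$. As in \cite{MT}, we call $V$ \emph{locally finitely generated} if each $V_r$ is finitely generated.

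\subsection{Finiteness in families}

Our main result is the following.

\begin{thm}\label{thm:main}
Let $\bX$ be a $\bG$-variety over $F$. The following are equivalent:
\begin{enumerate}
\item $P$ has finitely many orbits on $X$;
\item $C_c^\infty(X,R)$ is locally finitely generated for every $\ZZ[1/p]$-algebra $R$;
\item $C_c^\infty(X,\C)$ is locally finitely generated.
\end{enumerate}
\end{thm}

Every spherical variety satisfies (1). Indeed, a Borel subgroup has finitely many orbits over $\overline F$ \cite{Bri,Vin}, and the $F$-points of a $\bP$-orbit form finitely many $P$-orbits \cite{BS}. The group need not be quasi-split, the variety need not be homogeneous, smooth or affine, and $p$ is arbitrary.

We prove a twisted version at the same time. A closed $F$-subgroup $\bH\subseteq\bG$ is called \emph{$F$-spherical} if $P\backslash G/H$ is finite. Fix a character $\psi:F\to\mu_{p^\infty}\subseteq\C^\times$ that is trivial on $\OO$ but not on $\varpi^{-1}\OO$. Let $\nu:\bH\to\mathbb G_a$ be a homomorphism. Let $\Lambda$ be one of the rings $\ZZ[1/p]$ and $\ZZ[1/p,\mu_{p^\infty}]$, with the convention that $\nu=0$ in the first case. If $R$ is a $\Lambda$-algebra, we call a character $\tau:H\to R^\times$ \emph{standard} if it has the form
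$$\tau=(\psi\circ\nu)\cdot(\chi\circ\epsilon),$$
where $\epsilon:\bH\to\bT$ is a homomorphism to an $F$-torus and $\chi:T\to R^\times$ is a smooth character.

\begin{thm}\label{thm:twisted}
If $\bH$ is $F$-spherical and $\tau:H\to R^\times$ is standard, then $\ind_H^G(\tau)$ is locally finitely generated.
\end{thm}

For $\bG$ quasi-split and $\bH=\bN$, this contains the local finite generation of the Gelfand--Graev representation \cite{BH,DHKMb}, which is also used in \cite{MT}.

\subsection{Multiplicities and the action of the center}

The case $k=\C$, $\tau=1$, $i=0$ of the next statement is the conjecture of \cite{AAG} for $p$-adic fields.

\begin{corollary}\label{cor:mult}
Let $k$ be an algebraically closed field of characteristic different from $p$, and let $\pi$ be a smooth $k[G]$-module of finite length.
\begin{enumerate}
\item If $\bH$ is $F$-spherical and $\tau:H\to k^\times$ is standard, then $\Ext^i_H(\pi,\tau)$ is finite-dimensional for all $i\geq0$.
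\item If $P\backslash X$ is finite, then $\Ext^i_G(C_c^\infty(X,k),\pi)$ is finite-dimensional for all $i\geq 0$. For each open pro-$p$ subgroup $K$ there is a constant $c_K$, independent of $k$, such that
$$\dim\Hom_G(C_c^\infty(X,k),\pi)\leq c_K\dim\pi^K$$
for all irreducible $\pi$ with $\pi^K\neq0$.
\end{enumerate}
\end{corollary}

Over $\C$, finite generation and finiteness of higher $\Ext$ groups were obtained in \cite{AAG,AS} under the hypothesis that multiplicities are finite.

Let $\Z_R(G)$ be the center of the category of smooth $R[G]$-modules. For a character $\eta:\Z_R(G)\to k$ with values in an algebraically closed field, put $V_\eta=V\otimes_{\Z_R(G),\eta}k$.

\begin{corollary}\label{cor:center}
Suppose $P\backslash X$ is finite. Let $\ell\neq p$, let $R$ be a noetherian $\ZZ_\ell$-algebra, and put $V=C_c^\infty(X,R)$. Then $V$ is admissible over $\Z_R(G)$, each $\End_{R[G]}(V_r)$ is a finite $\Z_R(G)$-module, and each $V_\eta$ has finite length.
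\end{corollary}

The assertion about endomorphisms is a $p$-adic counterpart of Knop's theorem that the invariant differential operators on a spherical variety are finite over the center of the enveloping algebra \cite{KnoHC}.

We say that $\eta:\Z_{\ZZ_\ell}(G)\to k$ \emph{occurs in} $X$ if the center acts through $\eta$ on some irreducible quotient of $C_c^\infty(X,k)$. For matrices, the characters that occur form the graph of the theta correspondence of \cite[Sec 8.2]{MT}. In general they are the points of a scheme that is flat over $\ZZ_\ell$, which gives:

\begin{corollary}\label{cor:congruence}
Suppose $P\backslash X$ is finite and $\ell\neq p$. A character $\Z_{\ZZ_\ell}(G)\to\overline{\mathbb F}_\ell$ occurs in $X$ if and only if it is the reduction of a character $\Z_{\ZZ_\ell}(G)\to\overline{\ZZ}_\ell\subseteq\overline{\QQ}_\ell$ that occurs in $X$.
\end{corollary}

\subsection{Cuspidal functions and instability}

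The Jacquet modules of $C_c^\infty(X,R)$ can be handled by induction on the rank, as in \cite{AAG}. The difficulty lies in the cuspidal part. We call a smooth representation \emph{cuspidal} if its proper Jacquet modules vanish, and a function cuspidal if it generates such a representation under left translation.

\begin{thm}\label{thm:support}
Let $\bH$ be $F$-spherical, let $\nu:\bH\to\mathbb G_a$ be a homomorphism, and let $K\subseteq G$ be a compact open subgroup. There is a subset $\Sigma\subseteq G/H$, compact modulo $Z$, with the following property. Every left $K$-invariant cuspidal function $\phi:G\to\C$ satisfying $\phi(gh)=\psi(\nu(h))^{-1}\phi(g)$ for $h\in H$ vanishes outside the preimage of $\Sigma$.
\end{thm}

For symmetric varieties see \cite{KT}. In the symmetric and wavefront cases, every way of going to infinity in $G/H$ comes from a Weyl chamber of $G$, and one can compare $\phi$ with ordinary matrix coefficients. This comparison is not available in general, and we argue differently.

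Take an algebraic representation $V$ of $\bG$ and a vector $v$ whose line is stable under $\bH$. Under a small congruence subgroup, a function on $G/H$ breaks into pieces, each having a position $gv\in V$ and a frequency $\mu\in\fg^*$. If $(gv,\mu)$ is close to the null cone of $V\oplus\fg^*$, one element of $G$ makes both coordinates smaller. Repeating this step moves the function further than the cuspidal part of the Hecke algebra can reach, so its cuspidal projection is zero. This is carried out in Section~\ref{sec:nullcone}. In Section~\ref{sec:infinity} we show that, for spherical $\bH$, the relevant pairs approach the null cone as $gH$ goes to infinity, for one of two explicit choices of $v$. Section~\ref{sec:integral} passes from $\C$ to $\ZZ[1/p]$, and Section~\ref{sec:applications} proves the corollaries.

Lowering the level of a vector by conjugating a nearly nilpotent frequency is an idea of Howe \cite{How}, adapted to symmetric spaces by Rader and Rallis \cite{RR}. Here it is applied to position and frequency together. The geometry in Section~\ref{sec:infinity} is modelled on Knop's study of cotangent bundles \cite{Kno}. The passage to integral coefficients uses the second adjointness theorem of Dat, Helm, Kurinczuk and Moss \cite{DHKM}.

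\subsection{Further directions}

We do not identify the scheme of characters occurring in $X$. One expects a description through the dual group of $\bX$ \cite{SV}, extending the formula of \cite{MT} on Langlands parameters. Our bound on multiplicities depends on the depth, and we do not prove that it can be made uniform for spherical $\bX$. Finally, our arguments use that $F$ has characteristic zero, through the exponential map and the rationality of destabilizing cocharacters among other places.

\section{Cuspidal functions and the null cone}\label{sec:nullcone}

In this section the coefficients are complex, $\bH$ is any closed $F$-subgroup of $\bG$, and $\nu:\bH\to\mathbb G_a$ is any homomorphism. We give a criterion for a function to have zero cuspidal projection.

\subsection{Notation}\label{sec:notation}

Embed $\bG$ in some $\GL_d$ and put $\cL=\fg\cap p^2\mathrm{M}_d(\OO)$. For $n\geq0$ let
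$$K_n=\exp(\varpi^n\cL)=G\cap(1+p^2\varpi^n\mathrm M_d(\OO)).$$
These are open pro-$p$ subgroups, normal in $K_0$. For $s\leq n\leq2s$ the logarithm induces an isomorphism $K_s/K_n\simeq\varpi^s\cL/\varpi^n\cL$. If $\bH'$ is any closed $F$-subgroup and $x\in\cL\cap\fh'$, then $\exp(x)\in H'$. Indeed, an equation of $\bH'$ evaluated at $\exp(tx)$ is a power series that converges on $\OO$ and vanishes near $t=0$.

All norms on representations of $\bG$ are $K_0$-invariant and come from lattices. On $\fg$ we use the lattice $\cL$, on duals of subspaces of $\fg$ the dual norm, and on direct sums the maximum norm. For $s\leq n\leq 2s$, the characters of $K_s/K_n$ are then
$$\psi_\mu(\exp x)=\psi(\mu(x)),\qquad \mu\in\fg^*,\quad \|\mu\|\leq q^n.$$

Let $H^1\subseteq H$ be the common kernel of the $|\chi|$, where $\chi$ runs over the $F$-rational characters of $\bH$. It is open and unimodular, and it contains every compact subgroup of $H$. Put $Y=G/H^1$. For a point $y$ of $Y$ or of $G/H$, represented by $g\in G$, put
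$$\fh_y=\Ad(g)\fh,\qquad \nu_y=d\nu\circ\Ad(g)^{-1}\in\fh_y^*.$$
Let $\cS_\nu=\ind_{H^1}^G(\psi\circ\nu)$. We realize it as the space of locally constant functions on $G$ that satisfy $\phi(gh)=\psi(\nu(h))^{-1}\phi(g)$ for $h\in H^1$ and have compact support in $Y$. The group $G$ acts by left translation.

Fix $K=K_r$, and let $e_K$ be its idempotent in the Hecke algebra. We use two standard facts \cite{Ber}, \cite[Ch VI]{Ren}.
\begin{itemize}
\item The cuspidal representations form a direct factor of the category of smooth complex representations. Accordingly the Hecke algebra is the direct sum of a cuspidal ideal and a complementary ideal.
\item For each $n$ there is a compact $\Omega_n\subseteq G$ such that all $K_n$-biinvariant elements of the cuspidal ideal are supported in $\Omega_nZ$.
\end{itemize}
We write $e$ for the component of $e_K$ in the cuspidal ideal. Finally, put
$$\cK=\{\phi\in\cS_\nu:\ e_Kg\phi=0\text{ for all }g\in G\}.$$
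This is a $G$-stable subspace killed by $e$.

\subsection{Constraints on frequencies}

\begin{lemma}\label{lem:frequency}
Let $\|\mu\|\leq q^{2s}$, and suppose $K_s$ acts on $\phi\in\cS_\nu$ by $\psi_\mu$.
\begin{enumerate}
\item If $y$ is in the support of $\phi$, there is $\mu'\in\fg^*$ with $\|\mu-\mu'\|\leq q^s$ and $\mu'|_{\fh_y}=\nu_y$.
\item If $\phi\notin\cK$, there is $\mu''\in\fg^*$ with $\|\mu-\mu''\|\leq q^s$ that is $G$-conjugate to a form of norm at most $q^r$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $g$ represent $y$, and let $x\in\varpi^s\cL\cap\fh_y$. Then $h=g^{-1}\exp(x)g$ lies in a compact subgroup of $H$, hence in $H^1$, and $\nu(h)=\nu_y(x)$. Therefore
$$\psi(\mu(x))\phi(g)=\phi(\exp(-x)g)=\phi(gh^{-1})=\psi(\nu_y(x))\phi(g).$$
So $\mu|_{\fh_y}-\nu_y$ has norm at most $q^s$. It extends to $\fg$ with the same norm, and we subtract this extension from $\mu$.

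(2) If $e_Kg\phi\neq0$, then $\psi_\mu$ is trivial on $K_s\cap g^{-1}Kg$. Thus $\mu$ lies in the dual of the lattice $\varpi^s\cL\cap\Ad(g)^{-1}\varpi^r\cL$, which is the sum of the two dual lattices.
\end{proof}

\subsection{A measure of semistability}

By an \emph{$\bH$-eigenvector} we mean a nonzero vector $v$ in a finite-dimensional algebraic $F$-representation $V$ of $\bG/\bZ$, such that $\bH$ stabilizes the line $Fv$. Fix one. The function
$$\rho_v(gH^1)=\|gv\|$$
on $Y$ is well defined and invariant under $K_0Z$.

Choose a finite set $I$ of nonconstant bihomogeneous generators of the algebra $F[V\oplus\fg^*]^{\bG}$. Let $I^+\subseteq I$ consist of those of positive degree in $V$. The others are invariant polynomials on $\fg^*$.

\begin{definition}
For $x=gH$, let $\sigma_v(x)$ be the supremum of $|f(w,\mu)|$ over all $f\in I^+$, $w\in F\cdot gv$ and $\mu\in\fg^*$ such that
$$\|w\|\leq1,\qquad\|\mu\|\leq1,\qquad\mu|_{\fh_x}\in\OO\cdot\nu_x.$$
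If $I^+$ is empty we put $\sigma_v=0$.
\end{definition}

We also view $\sigma_v$ as a function on $Y$. It is $K_0$-invariant and unchanged when $v$ is rescaled. Since the polynomials are invariant and homogeneous, for each $\gamma\in G$ there is a constant $C_\gamma$ such that
\begin{equation}\label{eq:translate}
\sigma_v(\gamma x)\leq C_\gamma\,\sigma_v(x)\qquad\text{for all }x.
\end{equation}

We use Kempf's rational form of the Hilbert--Mumford criterion \cite[Sec 4]{Kem}. It says that if all nonconstant homogeneous invariants vanish at an $F$-point of a representation of a connected reductive $F$-group, then some $F$-rational cocharacter contracts that point to $0$.

\begin{lemma}\label{lem:contract}
There are $\delta_0>0$ and a finite set $\Gamma\subseteq G$ with the following property. If $u\in V\oplus\fg^*$ satisfies $\|u\|\leq1$ and $|f(u)|\leq\delta_0$ for all $f\in I$, then $\|\gamma u\|\leq q^{-1}$ for some $\gamma\in\Gamma$.
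\end{lemma}

\begin{proof}
By Kempf's theorem, the open sets $\{u:\|\gamma u\|\leq q^{-1}\}$, for $\gamma\in G$, cover the common zeros of $I$ in the unit ball. By compactness finitely many suffice. On the compact complement of their union in the unit ball, $\max_{f\in I}|f|$ has a positive lower bound.
\end{proof}

\subsection{Lowering the level}

Let $\cF_n(\delta)\subseteq\cS_\nu$ be the space of $K_n$-invariant functions supported on
$$\{y\in Y:\ \rho_v(y)\leq q^n,\ \sigma_v(y)\leq\delta\}.$$

\begin{lemma}\label{lem:descent}
There are $n_0\geq r$ and $C\geq1$, unchanged when $v$ is rescaled, such that for all $n>n_0$ and $\delta\leq\delta_0$,
$$\cF_n(\delta)\subseteq\cK+\sum_{\gamma\in\Gamma}\gamma^{-1}\cF_{n-1}(C\delta).$$
\end{lemma}

\begin{proof}
Let $C\geq1$ bound the $C_\gamma$ for $\gamma\in\Gamma$, and let $C_1$ be a common Lipschitz constant for the $f\in I$ on the unit ball. Put $s=\lceil n/2\rceil$. Choose $n_0\geq r$ so that, for $n>n_0$ and $\gamma\in\Gamma$,
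\begin{equation}\label{eq:large}
C_1q^{s-n}\leq\delta_0,\qquad C_1q^{r-n}\leq\delta_0,\qquad \varpi^{n-1}\cL\subseteq\Ad(\gamma)\varpi^s\cL\subseteq\cL.
\end{equation}

Restrict a function in $\cF_n(\delta)$ to the various $K_s$-orbits, and decompose each restriction under the abelian group $K_s/K_n$. This reduces us to a function $\phi\in\cF_n(\delta)$ with support one orbit $K_sy$, on which $K_s$ acts by $\psi_\mu$ with $\|\mu\|\leq q^n$. We may assume $\phi\notin\cK$. Let $g$ represent $y$, let $\mu',\mu''$ be as in Lemma~\ref{lem:frequency}, and consider the point
$$u=(\varpi^ngv,\ \varpi^n\mu)$$
of the unit ball.

Replacing $\mu$ by $\mu'$ or $\mu''$ changes each $f(u)$ by at most $C_1q^{s-n}$. For $f\in I^+$ we have $|f(\varpi^ngv,\varpi^n\mu')|\leq\sigma_v(y)\leq\delta_0$. For $f\in I\smallsetminus I^+$, invariance gives $|f(\varpi^n\mu'')|\leq C_1q^{r-n}$. Hence $|f(u)|\leq\delta_0$ for all $f\in I$. Lemma~\ref{lem:contract} provides $\gamma\in\Gamma$ with
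$$\|\gamma gv\|\leq q^{n-1},\qquad\|\gamma\mu\|\leq q^{n-1}.$$

By \eqref{eq:large} we have $K_{n-1}\subseteq\gamma K_s\gamma^{-1}\subseteq K_0$. The middle group acts on $\gamma\phi$ by $\exp(x)\mapsto\psi((\gamma\mu)(x))$, which is trivial on $K_{n-1}$. The support of $\gamma\phi$ lies in $K_0\gamma y$, where $\rho_v\leq q^{n-1}$ and $\sigma_v\leq C\delta$. Thus $\gamma\phi\in\cF_{n-1}(C\delta)$.
\end{proof}

\begin{prop}\label{prop:vanishing}
For each $\bH$-eigenvector $v$ there is $\varepsilon>0$ such that $e\phi=0$ whenever $\phi\in\cS_\nu^K$ is supported on one orbit $Ky$ with $\sigma_v(y)\leq\varepsilon$.
\end{prop}

\begin{proof}
Choose $B\geq1$ such that translation by an element of $\Omega_{n_0}Z$ multiplies $\rho_v$ by a factor between $B^{-1}$ and $B$. Choose $n_1$ with $q^{n_1-n_0}>B^2$, and put $\varepsilon=\delta_0C^{n_0-n_1}$. None of these constants changes when $v$ is rescaled. Given $\phi$ and $y$, we may therefore assume $\rho_v(y)=q^{n_1}$, so that $\phi\in\cF_{n_1}(\varepsilon)$.

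Applying Lemma~\ref{lem:descent} $n_1-n_0$ times, we find finitely many $g_i\in G$ and $\phi_i\in\cF_{n_0}(\delta_0)$ with $\phi-\sum g_i\phi_i\in\cK$. Hence
$$e\phi=\sum_i(e\,g_i\,e_{K_{n_0}})\,\phi_i.$$
Each $e\,g_i\,e_{K_{n_0}}$ is a $K_{n_0}$-biinvariant element of the cuspidal ideal, so it is supported in $\Omega_{n_0}Z$, whatever $g_i$ may be. It follows that $\rho_v\leq Bq^{n_0}$ on the support of $e\phi$. But $e$ itself is supported in $\Omega_{n_0}Z$, so also $\rho_v\geq B^{-1}q^{n_1}$ on that support. The two bounds are incompatible, and $e\phi=0$.
\end{proof}

\section{Instability at infinity}\label{sec:infinity}

In this section $\bH$ is $F$-spherical. A sequence in $G/H$ \emph{goes to infinity} if it eventually leaves every subset that is compact modulo $Z$. We show that Proposition~\ref{prop:vanishing} applies along such sequences, and deduce Theorem~\ref{thm:support}.

\subsection{Two eigenvectors}

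\begin{lemma}\label{lem:two}
There are $\bH$-eigenvectors $v'\in V'$ and $v''\in V''$, and a $\bG$-linear map $V'\to V''$ sending $v'$ to $v''$, such that $\|g_jv''\|/\|g_jv'\|\to0$ whenever $g_jH$ goes to infinity.
\end{lemma}

\begin{proof}
By Chevalley's theorem there is an $\bH$-eigenvector $v_1\in V_1$ whose line has stabilizer $\bH\bZ$. Let $\partial$ be the complement of the orbit $\bG/\bH\bZ$ in its Zariski closure in $\mathbb P(V_1)$. For large $d$, the space $J_d$ of degree $d$ forms vanishing on $\partial$ has zero locus exactly $\partial$. Let $V'$ be the dual of the space of all degree $d$ forms, let $V''=J_d^*$, and let $v'$ and $v''$ be evaluation at $v_1$.

Suppose the ratio does not tend to $0$. Then a subsequence of the lines $F\cdot g_jv_1$ converges to a point outside $\partial$, that is, to a point of $(\bG/\bH\bZ)(F)$. The $G$-orbits in this set are open, hence closed, and the orbit maps are open. So this subsequence of $(g_j)$ is bounded in $G/(\bH\bZ)(F)$. Since $HZ$ has finite index in $(\bH\bZ)(F)$ by \cite{BS}, the sequence $g_jH$ does not go to infinity.
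\end{proof}

\begin{prop}\label{prop:unstable}
Let $(x_j)$ be a sequence in $G/H$ that goes to infinity, with $\|\nu_{x_j}\|$ bounded. Then $\sigma_v(x_j)\to0$ along a subsequence, for $v=v'$ or for $v=v''$.
\end{prop}

The proof occupies the next three subsections. We are free to pass to subsequences. By \eqref{eq:translate}, we are also free to translate the whole sequence by a fixed element of $G$.

\subsection{The limit of the stabilizers}

Choose a representation $V_0$ of $\bG$ and $v_0\in V_0$ whose line has stabilizer $\bH$. Let $\tilde\bG=\bG\times\mathbb G_m^2$ act on $V_0\oplus V'$, with the torus scaling the two summands. The orbit $\tilde\bX$ of $(v_0,v')$ is quasi-affine, and the stabilizer of $(v_0,v')$ projects isomorphically onto $\bH$. For $z\in\tilde G\cdot(v_0,v')$, let $\fh_z\subseteq\tilde\fg$ be its stabilizer, and let $\nu_z$ be the pullback to $\fh_z$ of $\nu_x$, where $x$ is the image of $z$ in $G/H$.

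The group $\tilde P=P\times(F^\times)^2$ has finitely many orbits on $\tilde G\cdot(v_0,v')$. One of them is open, so $\tilde\bP$ has a dense orbit $\tilde\bX^\circ$ on $\tilde\bX$. We apply the local structure theorem, Proposition~\ref{prop:LST}, to $\tilde\bG$ and $\tilde\bX$, and keep its notation $\bQ=\bL\bU$, $\Delta$, $\lambda$, $\mu_\Delta$, $\bS$, $E_i$, $\fl^+$. In particular
\begin{equation}\label{eq:dims}
\dim\tilde\bX=\dim\fu+\dim\bS,\qquad \dim\fh=\dim\fu+\dim\fl-\dim\bS.
\end{equation}

Lift $x_j$ to $z_j\in\tilde G\cdot(v_0,v')$. Evaluation at $z_j$ spans a line in $E_i^*$, which does not depend on the lift. We may assume these lines converge to lines $F\xi_i$. Each of the countably many conditions
$$(g\xi_i)|_{E_i^{\bU}}\neq0,\qquad gz_j\in\tilde\bX^\circ$$
defines a dense open set of $g\in G$. By Baire's theorem we can translate the sequence so that they all hold for $g=1$.

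We may next assume that all $z_j$ lie in one orbit $\tilde Pz_*$, with $z_*\in\bS(F)$. Changing the lifts, we get
$$z_j=p_jz_*,\qquad p_j\in P.$$
Since $M/A$ is compact, we may assume $p_j\in NAm_j$, with $m_j$ converging to some $m\in M$.

Finally, we may assume that $\fh_{z_j}$ converges in the Grassmannian to a subalgebra $\fh_\infty\subseteq\tilde\fg$. As the $\nu_{z_j}$ are bounded, we may assume that their graphs converge to the graph of a linear form $\nu_\infty$ on $\fh_\infty$. Passing to the limit shows that $\nu_\infty$ vanishes on $[\fh_\infty,\fh_\infty]$, and that $\fh_\infty$ kills every $\xi_i$.

The forms $\mu_\Delta(z_j)$ converge to
$$\mu_\infty:\ x\mapsto\xi_1(x\Delta)/\xi_1(\Delta).$$
This form vanishes on $\fh_\infty$ and restricts to $d\lambda$ on $\fq$. By Proposition~\ref{prop:LST}(2), its stabilizer $\fl_\infty$ in $\tilde\fg$ satisfies $\fq=\fl_\infty\oplus\fu$.

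\begin{lemma}\label{lem:transverse}
We have $\dim(\fh_\infty\cap\fq)\leq\dim\fl-\dim\bS$, and hence $\fh_\infty+\fq=\tilde\fg$.
\end{lemma}

\begin{proof}
Let $x\in\fh_\infty\cap\fq$. Then $x\Delta$ is a multiple of $\Delta$ killed by $\xi_1$, so it is zero. For any $x'\in\tilde\fg$ we get
$$\xi_1([x,x']\Delta)=\xi_1(xx'\Delta)=0.$$
Thus $x\in\fl_\infty$, and the projection $x\mapsto\bar x$ from $\fh_\infty\cap\fq$ to $\fl=\fq/\fu$ is injective.

The group $NA$ acts on $E_i^{\bU}$ by scalars. On this space, evaluation at $z_j$ is therefore proportional to evaluation at $m_jz_*$. Evaluation at $mz_*$ is nonzero there, because a nonzero $\tilde\bP$-stable space of functions has no common zero on $\tilde\bX^\circ$. So $\xi_i|_{E_i^{\bU}}$ is a nonzero multiple of evaluation at $mz_*$.

As $x$ kills $\xi_i$, we obtain $(\bar x\varphi)(mz_*)=0$ for all $i$ and all $\varphi\in E_i^{\bU}$. These functions define an immersion of $\bS$, so $\bar x$ stabilizes $mz_*$. Since $\bS$ is homogeneous under $\bL$, this proves the inequality. The second assertion follows from \eqref{eq:dims}.
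\end{proof}

\subsection{The limit of the cotangent spaces}

Let $\tilde G$ act on $\tilde\fg^*\oplus F$, trivially on the second summand. Put
$$\cD_z=\{(\mu,t):\ \mu|_{\fh_z}=t\nu_z\},\qquad \cD_\infty=\{(\mu,t):\ \mu|_{\fh_\infty}=t\nu_\infty\}.$$
These spaces have dimension $\dim\tilde\bX+1$. We have $g\cD_z=\cD_{gz}$, and every limit of elements of the $\cD_{z_j}$ lies in $\cD_\infty$. The space $\cD_\infty$ is stable under $\fh_\infty$, because $\nu_\infty$ vanishes on brackets. Put
$$\cC=\{(\mu,t)\in\cD_{z_*}:\ \mu|_\fu=0\},$$
a space of dimension at least $\dim\bS+1$.

\begin{lemma}\label{lem:cotangent}
For each $(\mu,t)\in\cC$, the sequence $(p_j\mu,t)$ converges. The space $\cC_\infty$ of these limits contains $(\mu_\infty,0)$, and
$$\cD_\infty=\cC_\infty\oplus\fh_\infty\cdot(\mu_\infty,0).$$
\end{lemma}

\begin{proof}
The semisimple algebra $\fl^+$ lies in $\fh_{z_*}$, so $\nu_{z_*}$ vanishes on it. Hence $\mu$ vanishes on $\fu+\fl^+$. The group $NA$ acts trivially on $\fq/(\fu+\fl^+)$, so
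$$(p_j\mu)|_\fq=(m_j\mu)|_\fq\longrightarrow(m\mu)|_\fq.$$
The restriction of $p_j\mu$ to $\fh_{z_j}$ is $t\nu_{z_j}$, which is bounded. By Lemma~\ref{lem:transverse}, a vector of $\tilde\fg$ can be written as a sum of vectors of $\fh_{z_j}$ and $\fq$ that are bounded independently of $j$. So $(p_j\mu)$ is bounded. Any limit point is determined by its restrictions to $\fq$ and $\fh_\infty$, so the sequence converges.

If the limit is zero, then $t=0$ and $\mu$ vanishes on $\fq+\fh_{z_*}=\tilde\fg$. Hence $\dim\cC_\infty\geq\dim\bS+1$. The element $(\mu_\Delta(z_*),0)$ of $\cC$ has limit $(\mu_\infty,0)$, by equivariance of $\mu_\Delta$.

Since $\fl_\infty\subseteq\fq$, Lemma~\ref{lem:transverse} and \eqref{eq:dims} give
$$\dim(\fh_\infty\cdot\mu_\infty)=\dim\fh-\dim(\fh_\infty\cap\fl_\infty)\geq\dim\fu.$$
The forms in $\fh_\infty\cdot\mu_\infty$ vanish on $\fh_\infty$ and on $\fl_\infty$, while those occurring in $\cC_\infty$ vanish on $\fu$. As $\fh_\infty+\fl_\infty+\fu=\tilde\fg$, the sum in the statement is direct. Its dimension is at least $\dim\bS+1+\dim\fu=\dim\cD_\infty$.
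\end{proof}

\subsection{Vanishing of the invariants}

\begin{proof}[Proof of Proposition~\ref{prop:unstable}]
Let $z_j'$ and $z_j''$ be the images of $z_j$ in $V'$ and $V''$. If $(z_j')$ is unbounded, pass to a subsequence with $\|z_j'\|\to\infty$ and take $(V,v)=(V',v')$. Otherwise $\|z_j''\|\to0$ by Lemma~\ref{lem:two}, and we take $(V,v)=(V'',v'')$. Let $w_j$ and $w_*$ be the images of $z_j$ and $z_*$ in $V$. Choose $c_j\in F^\times$ with $\|c_jw_j\|=1$. We may assume that $c_jw_j$ converges to some $w_\infty$.

Let $f\in I^+$ have degree $d>0$ in $V$. We regard it as a function on $V\times\tilde\fg^*$ through restriction of forms to $\fg$. For $(\mu,t)\in\cC$, invariance under $p_j\in G$ gives
$$f(w_j,p_j\mu)=f(w_*,\mu).$$
If $\|w_j\|\to0$, the left side tends to $0$ because $(p_j\mu)$ is bounded, so $f(w_*,\mu)=0$. If $\|w_j\|\to\infty$, then $c_j\to0$. In both cases
$$f(c_jw_j,p_j\mu)=c_j^d\,f(w_*,\mu)\longrightarrow0.$$
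Thus the polynomial $\Phi(\mu,t)=f(w_\infty,\mu)$ on $\cD_\infty$ vanishes on $\cC_\infty$.

The line $Fw_\infty$ is stable under $\fh_\infty$. So the zero set of $\Phi$ is stable under $\exp(x)$ for small $x\in\fh_\infty$. By Lemma~\ref{lem:cotangent}, the analytic map $(x,c)\mapsto\exp(x)c$ from a neighborhood of $(0,(\mu_\infty,0))$ in $\fh_\infty\times\cC_\infty$ to $\cD_\infty$ is a submersion at that point. Hence $\Phi$ vanishes on a nonempty open set, and so on all of $\cD_\infty$.

Suppose that $\sigma_v(x_j)$ does not tend to $0$. Along a subsequence there are then $f\in I^+$, forms $\mu_j\in\fg^*$ of norm at most $1$, and $t_j\in\OO$, such that $\mu_j|_{\fh_{x_j}}=t_j\nu_{x_j}$ and $|f(c_jw_j,\mu_j)|$ is bounded away from $0$. Pull $\mu_j$ back to $\tilde\fg$. Then $(\mu_j,t_j)\in\cD_{z_j}$ is a bounded sequence, and a limit point is an element of $\cD_\infty$ at which $\Phi\neq0$. This is a contradiction.
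\end{proof}

\subsection{Compactness of the support}

\begin{proof}[Proof of Theorem~\ref{thm:support}]
We may assume $K=K_r$. If the theorem fails, there are functions $\phi_j$ as in its statement and elements $g_j$ with $\phi_j(g_j)\neq0$, such that $x_j=g_jH$ goes to infinity. Let $\phi_j'$ be the restriction of the complex conjugate of $\phi_j$ to $Kg_jH^1$, extended by zero. It lies in $\cS_{-\nu}^K$. Lemma~\ref{lem:frequency}(1), with $\mu=0$, shows that $\|\nu_{x_j}\|\leq q^r$. Propositions~\ref{prop:unstable} and~\ref{prop:vanishing}, applied to $-\nu$, give $e\phi_j'=0$ for some $j$.

The space $Y$ has a $G$-invariant measure. We have $e\phi_j=\phi_j$, and $e$ is invariant under $g\mapsto g^{-1}$ because contragredients of cuspidal representations are cuspidal. Therefore
$$0<\int_Y\phi_j\phi_j'=\int_Y(e\phi_j)\phi_j'=\int_Y\phi_j\,(e\phi_j')=0,$$
which is absurd.
\end{proof}

\section{Finite generation over $\ZZ[1/p]$}\label{sec:integral}

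In this section we prove Theorems~\ref{thm:main} and~\ref{thm:twisted}. Over $\Lambda$ the cuspidal representations are not a direct factor of the category. We get around this by clearing the denominators of the idempotent $e$.

\subsection{Locally finitely generated representations}\label{sec:facts}

Both choices of $\Lambda$ are noetherian. For the second, a prime $\ell\neq p$ is unramified and finitely decomposed in $\QQ(\mu_{p^\infty})$. So $\Lambda/c\Lambda$ is artinian for every integer $c\neq0$, and every nonzero ideal contains such an integer.

Over a noetherian $\ZZ[1/p]$-algebra $R$ we use the following results.
\begin{enumerate}
\item[(a)] For each $r$, the representations of depth $r$ are generated by their $K$-invariants once $K$ is small enough. Parabolic induction and Jacquet functors preserve depth. See \cite[App A]{Dat}, \cite[II.5]{Vig} and \cite[Sec 3.3]{MT}.
\item[(b)] The Jacquet functor $\mathfrak r_Q$ of a parabolic subgroup $Q$ has a left adjoint $\mathfrak i'_Q$. It is induction from the opposite parabolic, twisted by a modulus character \cite[Cor 1.3]{DHKM}.
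\item[(c)] Subrepresentations of finitely generated representations are finitely generated, and parabolic induction preserves finite generation. These follow from (b) by \cite{Dat}; see \cite[Sec 1]{DHKM}.
\end{enumerate}

For $K$ open and pro-$p$, let $\cH_R(G,K)$ be the Hecke algebra. Only finitely many depths contribute to $V^K$, and the submodules of $V^K$ inject into the set of subrepresentations of $V$. So if $V$ is locally finitely generated, then $V^K$ is a noetherian $\cH_R(G,K)$-module. Conversely, $V$ is locally finitely generated if $V^K$ is finitely generated for arbitrarily small $K$. Local finite generation is preserved by subquotients, extensions, parabolic induction and Jacquet functors. It is also preserved by arbitrary extension of scalars.

\subsection{Twists and Jacquet modules}

We argue by induction on the semisimple $F$-rank of $\bG$. This rank does not change when $\bG$ is multiplied by a torus, which lets us dispose of the factor $\chi\circ\epsilon$.

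\begin{lemma}\label{lem:twist}
Suppose that $\ind_H^G(\psi\circ\nu)$ is locally finitely generated over $\Lambda$ for all $(\bG,\bH,\nu)$, with $\bH$ $F$-spherical and $\bG$ of a given semisimple $F$-rank. Then Theorem~\ref{thm:twisted} holds for all groups of that rank.
\end{lemma}

\begin{proof}
Let $\tau=(\psi\circ\nu)(\chi\circ\epsilon)$. The graph $\bH'\subseteq\bG\times\bT$ of $\epsilon$ is $F$-spherical. Over $R$ we have
$$\ind_{H'}^{H\times T}(\psi\circ\nu)\simeq(\psi\circ\nu)\otimes C_c^\infty(T,R),$$
where $(h,t)$ acts on $T$ by translation by $t\epsilon(h)^{-1}$. Choose a Haar measure on $T$ giving volume $1$ to an open pro-$p$ subgroup of $\ker\chi$. Integration gives a surjection from $C_c^\infty(T,R)$ onto the character $\chi^{-1}$. Inducing, we obtain a surjection
$$\ind_{H'}^{G\times T}(\psi\circ\nu)\otimes_\Lambda R\longrightarrow\ind_H^G(\tau)\boxtimes\chi^{-1}.$$
The source is locally finitely generated, and $T$ acts on the target by a fixed smooth character. The claim follows.
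\end{proof}

\begin{lemma}\label{lem:jacquet}
Assume Theorem~\ref{thm:twisted} for groups of smaller semisimple $F$-rank than $\bG$. Let $\bH$ be $F$-spherical and put $V=\ind_H^G(\psi\circ\nu)$, over $\Lambda$. Then $\mathfrak r_Q(V)$ is locally finitely generated for every proper parabolic $F$-subgroup $\bQ=\bL\bU$ containing $\bP$.
\end{lemma}

\begin{proof}
The finitely many $Q$-orbits on $G/H$ give a finite filtration of $V|_Q$. Its subquotients have the form $\ind_{D}^Q(\psi\circ\nu')$, where $\mathbf D$ is the intersection of $\bQ$ with a conjugate of $\bH$, and $\nu'$ is the restriction of the corresponding conjugate of $\nu$.

Let $\mathbf D_L$ be the image of $\mathbf D$ in $\bL$. The kernel is unipotent, so $D\to D_L$ is surjective. Thus $(P\cap L)\backslash L/D_L=P\backslash Q/D$ is finite, and $\mathbf D_L$ is $F$-spherical in $\bL$.

If $\nu'$ is nonzero on $\mathbf D\cap\bU$, the $U$-coinvariants of the subquotient vanish. Otherwise $\nu'$ factors through $\mathbf D_L$, and integration over $U/(U\cap D)$ identifies the coinvariants with
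$$\ind_{D_L}^L\bigl((\psi\circ\nu')\,|\epsilon|\bigr).$$
Here $\epsilon$ is the algebraic character by which $\mathbf D_L$ acts on $\det(\fu/\fu\cap\mathfrak d)$. The inducing character is standard, so this representation is locally finitely generated by hypothesis. We conclude by exactness of $\mathfrak r_Q$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:twisted}}

By Lemma~\ref{lem:twist} we need only treat $V=\ind_H^G(\psi\circ\nu)$ over $\Lambda$, assuming the theorem in smaller rank. Take $K=K_r$ and $\cH=\cH_\Lambda(G,K)$, with unit $1=e_K$. We show that $V^K$ is a finitely generated $\cH$-module.

For a smooth $\Lambda[G]$-module $W$, let $W'\subseteq W$ be the sum of the images of the counits
$$\mathfrak i'_Q\mathfrak r_Q(W)\longrightarrow W,$$
where $\bQ$ runs over the proper parabolic $F$-subgroups containing $\bP$. In rank zero this sum is empty. The subrepresentation $W'$ is functorial in $W$. Applying $\mathfrak r_Q$ to the counit gives a split surjection, so $W/W'$ is cuspidal. By Lemma~\ref{lem:jacquet} and Subsection~\ref{sec:facts}, $(V')^K$ is finitely generated over $\cH$.

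Now take $\cP=\ind_K^G\Lambda$, so that $\cP^K=\cH$, and put $J=(\cP')^K$. Each $\phi\in V^K$ defines a map $\cP\to V$, and functoriality gives
\begin{equation}\label{eq:J}
J\cdot V^K\subseteq(V')^K.
\end{equation}
Since $(\cP/\cP')\otimes_\Lambda\C$ is cuspidal, $e$ acts as the identity on its $K$-invariants. Therefore $1-e\in J\otimes_\Lambda\C$. The cuspidal ideal and its complement are stable under automorphisms of $\C$, so $e$ has rational coefficients in the basis of double cosets. It follows that $c(1-e)\in J$ for some integer $c\geq1$. In particular $ce\in\cH$.

Let $\Sigma$ be as in Theorem~\ref{thm:support}, enlarged to a finite union of $KZ$-orbits. Let $V_\Sigma\subseteq V^K$ consist of the functions supported on $\Sigma$. This is a finitely generated $\Lambda[Z]$-module. For $\phi\in V^K$, the function $ce\phi\in V^K$ is cuspidal as a complex-valued function, so it lies in $V_\Sigma$. With \eqref{eq:J} we obtain
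$$c\phi=c(1-e)\phi+ce\phi\in(V')^K+\cH\cdot V_\Sigma.$$
The right side is a finitely generated module over the noetherian ring $\cH$. Hence its submodule $cV^K$ is finitely generated. As $V$ is torsion-free, $V^K\simeq cV^K$. \qed

\subsection{Proof of Theorem~\ref{thm:main}}

Assume (1). The finitely many $G$-orbits on $X$ give a filtration of $C_c^\infty(X,\ZZ[1/p])$ with subquotients $C_c^\infty(G/H,\ZZ[1/p])$, where each $\bH$ is $F$-spherical. Theorem~\ref{thm:twisted} and extension of scalars give (2). Clearly (2) implies (3).

Suppose that (1) fails. Choose a closed $\bP$-stable $F$-subvariety $\bY\subseteq\bX$ that is minimal with $P\backslash Y$ infinite. By minimality $\bY$ is irreducible and $Y$ is Zariski dense in it, so $\bY$ is geometrically irreducible. It has no dense $\bP$-orbit, by minimality and \cite{BS}. Rosenlicht's theorem gives a nonconstant $\bP$-invariant rational function $t$ on $\bY$, defined over $F$. Let $\bY_0$ be a dense open $\bP$-stable subvariety on which $t$ is regular and smooth, and in which all $\bN$-orbits have the same dimension. Then $t:Y_0\to F$ is open, and the $N$-orbits are closed in $Y_0$.

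Choose a nonempty compact open $\Omega\subseteq Y_0$, and an open pro-$p$ subgroup $K_M\subseteq M$ stabilizing it. Choose infinitely many disjoint nonempty compact open sets $B_i\subseteq t(\Omega)$, and put $W_i=C_c^\infty(t^{-1}(B_i),\C)$. Then $\bigoplus_iW_i$ is a subquotient of $C_c^\infty(X,\C)|_P$.

The characteristic function of $\Omega\cap t^{-1}(B_i)$ is $K_M$-invariant. It has positive integral over some $N$-orbit, so its image in $(W_i)_N$ is nonzero. Thus the $K_M$-invariants of $\mathfrak r_P(C_c^\infty(X,\C))$ have an infinite direct sum of nonzero modules as a subquotient, and are not noetherian. By Subsection~\ref{sec:facts}, (3) fails. \qed

\section{Applications to multiplicities and congruences}\label{sec:applications}

We now deduce the three corollaries of the introduction.

\subsection{Finiteness of multiplicities}

\begin{proof}[Proof of Corollary~\ref{cor:mult}]
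Let $V$ be a locally finitely generated $k[G]$-module. The representation $\pi$ is admissible \cite[II.2.8]{Vig} and involves finitely many depths. By Subsection~\ref{sec:facts}(c), the corresponding summand of $V$ has a projective resolution by finite sums of representations $\ind_K^Gk$, with $K$ open and pro-$p$. Hence each $\Ext^i_G(V,\pi)$ is finite-dimensional. With Theorem~\ref{thm:main}, this proves the first part of (2).

For (1), Frobenius reciprocity and duality give
$$\Ext^i_H(\pi,\tau)\simeq\Ext^i_G(\pi,\Ind_H^G\tau)\simeq\Ext^i_G(\ind_H^G(\tau^{-1}\delta),\pi^\vee),$$
where $\delta$ is the absolute value of an algebraic character of $\bH$. The character $\tau^{-1}\delta$ is standard, so Theorem~\ref{thm:twisted} applies.

Finally, suppose $C_c^\infty(X,\ZZ[1/p])^K$ has $c_K$ generators over the Hecke algebra. If $\pi$ is irreducible with $\pi^K\neq0$, a nonzero $G$-map $C_c^\infty(X,k)\to\pi$ is surjective, and so is nonzero on $K$-invariants. A map is therefore determined by the images of these generators in $\pi^K$.
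\end{proof}

\subsection{Characters of the center}

\begin{proof}[Proof of Corollary~\ref{cor:center}]
We use \cite[Th 1.2]{DHKM}. It says that, for a finitely generated smooth $R[G]$-module $W$ with $R$ a noetherian $\ZZ_\ell$-algebra, the image of $\Z_R(G)$ in $\End_{R[G]}(W)$ is a finitely generated $R$-algebra over which $W$ is admissible. By Theorem~\ref{thm:main} this applies to $W=V_r$. Call the image $\cT_r$. Since only finitely many depths contribute to $V^K$, the module $V$ is admissible over $\Z_R(G)$.

If $V_r^K$ generates $V_r$, then $\End_{R[G]}(V_r)$ embeds in $\End_{\cT_r}(V_r^K)$, which is finite over the noetherian ring $\cT_r$. Lastly, $\eta$ is nonzero on at most one depth idempotent. So $V_\eta$ is finitely generated and admissible over $k$, and has finite length by \cite[II.5.10]{Vig}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:congruence}]
Take $R=\ZZ_\ell$ above. We claim that a character $\eta$ with values in an algebraically closed field occurs in $X$ if and only if it factors through some $\cT_r$. Necessity is clear. Conversely, for $K$ small, $V_r^K$ is a finite faithful $\cT_r$-module. Nakayama's lemma gives $(V_r)_\eta\neq0$, and this finitely generated representation has an irreducible quotient.

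The algebra $\cT_r$ is of finite type over $\ZZ_\ell$. It is flat, because it acts faithfully on a torsion-free module. Each of its $\overline{\mathbb F}_\ell$-points therefore lifts to a $\overline\ZZ_\ell$-point. Together with the claim, this proves both implications.
\end{proof}

\appendix

\section{The local structure theorem}

The following is a form of the local structure theorem of Brion, Luna and Vust \cite{BLV}. Versions over non-closed fields are due to Knop, Kr\"otz and Schlichtkrull \cite{KKS,KK}. We include a proof, following the method of \cite{Kno}, in order to have exactly the statement used in Section~\ref{sec:infinity}.

\begin{prop}\label{prop:LST}
Let $\bX=\bG/\bH$ be quasi-affine, and suppose $\bP$ has a dense orbit $\bX^\circ$. There are a parabolic $F$-subgroup $\bQ=\bL\bU\supseteq\bP$ with $\bL\supseteq\bM$, and a $\bQ$-eigenfunction $\Delta\in F[\bX]$ with character $\lambda$, such that the following hold.
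\begin{enumerate}
\item $\bX^\circ=\{\Delta\neq0\}$. The map $\mu_\Delta:\bX^\circ\to\fg^*$ given by $\mu_\Delta(z)(x)=(x\Delta)(z)/\Delta(z)$ is $\bQ$-equivariant. The form $\mu_\Delta(z)$ restricts to $d\lambda$ on $\fq$ and vanishes on the stabilizer of $z$.
\item If $\mu\in\fg^*$ restricts to $d\lambda$ on $\fq$, its stabilizer in $\fg$ is a complement to $\fu$ in $\fq$.
\item There is a closed $\bL$-homogeneous $F$-subvariety $\bS\subseteq\bX^\circ$ such that $\bU\times\bS\to\bX^\circ$ is an isomorphism.
\item There are finitely many irreducible $\bG$-submodules $E_i\subseteq F[\bX]$, with $E_1^{\bU}=F\Delta$, such that the functions in the $E_i^{\bU}$ define an immersion of $\bS$. On each $E_i^{\bU}$, the group $\bN$ acts trivially and $\bA$ acts by a character.
\item The sum $\fl^+$ of the isotropic simple ideals of $\fl$ acts trivially on $\bS$.
\end{enumerate}
\end{prop}

\begin{proof}
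We first construct $\bP$-eigenfunctions. Let $W\subseteq F[\bX]^{\bN}$ be a nonzero finite-dimensional $\bM$-module on which $\bA$ acts by a character $\alpha$. Write $\bM=\bM_1\bA$ with $\bM_1$ connected, reductive and anisotropic. Evaluation at a suitable point of $X$ is a nonzero element of $W^*$. Since $\bM_1$ has no nontrivial $F$-cocharacter, Kempf's theorem gives an $\bM_1$-invariant form on $W^*$, of some degree $d>0$, that does not vanish at this element. This is a polynomial of degree $d$ in the functions of $W$, and defines a nonzero $\bP$-eigenfunction of $\bA$-weight $d\alpha$.

The ideal of $\bX\smallsetminus\bX^\circ$ is nonzero and $\bP$-stable, so it contains such a $W$. It therefore contains a nonzero $\bP$-eigenfunction. Choose one, $\Delta$, for which the stabilizer $\bQ$ of the line $F\Delta$ is minimal. An eigenfunction has no zero on the dense orbit, and (1) follows.

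Eigenfunctions of $\bP$ are highest weight vectors. So the stabilizer of the line of a product is the intersection of the stabilizers of the lines of the factors. By minimality, $\bQ$ stabilizes the line of every $\bP$-eigenfunction in $F[\bX]$.

As $\bQ$ is the full stabilizer of $F\Delta$, the character $\lambda$ pairs nontrivially with the coroot of every root in $\fu$. Extend $d\lambda$ to $\mu_0\in\fg^*$ by zero on the opposite nilradical. Then $\mu_0$ has stabilizer $\fl$, and $\bU$ acts simply transitively on the affine space $\mu_0+\fq^\perp$. This gives (2). It also gives (3), with $\bS=\mu_\Delta^{-1}(\mu_0)$, because $\bX^\circ$ is a single $\bQ$-orbit.

Let $E\subseteq F[\bX]$ be irreducible over $F$. Then $E^{\bN}$ is irreducible under $\bM$, so $\bA$ acts on it by a character $\alpha$. By the first paragraph, a multiple of $\alpha$ is the weight of a $\bP$-eigenfunction, and hence extends to $\bL$. So $\alpha$ is fixed by the relative Weyl group of $\bL$. It is the highest $\bA$-weight of $E^{\bU}$, and therefore also the lowest. Thus $\bA$ acts on $E^{\bU}$ by $\alpha$, and $E^{\bU}=E^{\bN}$.

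The variety $\bS$ is quasi-affine, and $F[\bS]=F[\bX]^{\bU}[1/\Delta]$. So finitely many of the spaces $E^{\bU}$, including $F\Delta$, define an immersion of $\bS$. This proves (4). It also shows that $\bN\cap\bL$ acts trivially on $\bS$. The ideal of $\fl$ generated by its Lie algebra is $\fl^+$, which proves (5).
\end{proof}

\end{document}
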